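\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\X}{\mathfrak X}
\newcommand{\A}{\mathcal A}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\DT}{\mathcal{DT}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\sMF}{\mathcal{MF}}
\newcommand{\Or}{\mathrm{Or}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dq}{/\!\!/}

\title{Donaldson--Thomas categories of stacks and categorical wall-crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Categorical Hall algebras of quivers with potential are built from matrix factorizations on quotient stacks. A moduli stack of semistable sheaves on a Calabi--Yau threefold has such a description only locally over its good moduli space. For a $(-1)$-shifted symplectic quotient stack with a good moduli space and a spin orientation, we glue the local categories of equivariant matrix factorizations into a sheaf of dg categories on the analytic good moduli space. We use it to prove categorical wall-crossing in this generality: flops induce equivalences and flips induce semiorthogonal decompositions. We also obtain quasi-BPS categories for symmetric stacks.
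\end{abstract}

\maketitle

\section{Introduction}

\subsection{From quivers to threefolds}
For a quiver with potential $(Q,W)$, P\u adurariu \cite{Pa} studies matrix factorizations of $\mathrm{Tr}\,W$ on the stacks of semistable representations. These categories form a Hall algebra, and a change of stability is described by semiorthogonal decompositions.

The motivation is a Calabi--Yau threefold $Y$. Near a polystable sheaf, a moduli stack of semistable sheaves on $Y$ is the critical locus of a potential on the Ext quiver \cite{To1}. Kontsevich--Soibelman \cite[Section 8.1]{KS} and Toda \cite{To2} conjectured that the local categories glue, given a suitable orientation. Toda further conjectured that a wall-crossing which is a d-critical flip or flop induces a fully faithful functor or an equivalence between the glued categories \cite{To2,To3}. A wall is a stack with positive dimensional stabilizers. We construct the categories for such stacks, and then prove the wall-crossing statement for the flips and flops defined below.

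\subsection{Donaldson--Thomas categories}
Let $\X$ be a derived stack with a $(-1)$-shifted symplectic form $\omega$ \cite{PTVV}. We always make the following assumption, and keep its data fixed.

\textbf{Assumption A.} We have $\X=[\mathcal Z/G]$, with $G$ reductive and $\mathcal Z$ a derived scheme of finite presentation. The underlying reduced scheme $Z$ is a locally closed invariant subscheme of a smooth $G$-variety $M$, and it has a separated good quotient $\pi\colon Z\to X$.

We give $X$ the analytic topology. For $x\in X$, let $z$ be a point of the closed orbit over $x$, let $H$ be its stabilizer, and let $T_x=H^0(\mathbb T_{\X}|_z)$. Some statements also need:

\textbf{Assumption B.} Each such $H$ is connected, and $\pi_1(H)$ is torsion free.

A Darboux chart $(U,f)$ presents $\X$, \'etale locally on $X$, as the critical locus of $f\colon[U/G]\to\mathbb A^1$. It has a sheaf $\sMF(U,f)$ of equivariant matrix factorizations, see Subsection \ref{ss:mf}.

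\begin{thm}\label{thm:glue}
There is a sheaf of spaces $\Or$ on $X$, whose sections we call spin orientations. Each spin orientation defines a sheaf $\DT$ of $\Z/2$-graded dg categories on $X$. These have the following properties.

(a) Locally on $X$, the sheaf $\DT$ is equivalent to $\sMF(U,f)$ for some Darboux chart.

(b) A Darboux chart $(U,f)$ determines a spin orientation over its domain, and for this orientation $\DT\simeq\sMF(U,f)$.

(c) Let $Z'\subset Z$ be an invariant open subset with a separated good quotient $X'$, and let $\theta\colon X'\to X$ be the induced map. Then spin orientations restrict, and there is a restriction functor $\DT\to\theta_*\DT'$.

(d) Under Assumption B, a square root of $\det\mathbb L_\X$ on $[Z/G]$ has an obstruction class in $H^3([Z/G],\Z/2)$. A spin orientation exists if and only if this class vanishes for some square root.
\end{thm}

We write $\mathrm{DT}(\X)$ for the global sections of $\DT$. By (b), for a quiver with potential we recover the categories of \cite{Pa}, with holomorphic in place of regular functions on the good moduli space.

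\subsection{Wall-crossing}
Let $\ell^\pm\in\mathrm{Pic}(\X)_{\mathbb Q}$, and let $\X^\pm\subset\X$ be the semistable loci relative to $X$. They satisfy Assumption A, and their good moduli spaces $\theta^\pm\colon X^\pm\to X$ are projective over $X$. Call a rational character of $H$ \emph{generic} for a representation $R$ if it lies in no proper subspace of the weight space spanned by weights of $R$.

We say that $(\ell^-,\ell^+)$ is a \emph{flip} if there is a perfect complex $\mathcal V$ on $\X$ such that, for every $x$, we can write $T_x=R\oplus R'$ with:
\begin{enumerate}
\item $R$ self-dual, and $\ell^-$ generic for $R$;
\item $[R']=[\mathcal V_z]$ modulo trivial representations of $H$;
\item the $\ell^-$-semistable locus of $T_x$ equal to $R^{\mathrm{ss}}\times R'$.
\end{enumerate}
It is a \emph{flop} if moreover $\mathcal V=0$, and always $R'=0$ and $\ell^+$ is generic for $R$.

\begin{thm}\label{thm:wall}
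Suppose that $\X$ satisfies Assumption B and has a spin orientation. A flip induces a fully faithful functor $\theta^-_*\DT^-\to\theta^+_*\DT^+$ with a right adjoint, and hence a semiorthogonal decomposition
\[\mathrm{DT}(\X^+)=\langle\mathcal C,\mathrm{DT}(\X^-)\rangle.\]
For a flop, this functor is an equivalence.
\end{thm}

\subsection{Calabi--Yau threefolds}
Stacks of semistable sheaves on a projective Calabi--Yau threefold satisfy Assumptions A and B, by the Quot scheme construction. The square root in (d) exists by Joyce--Upmeier \cite{JU}. Suppose that a spin orientation is given on the stack in question.

If all Ext quivers are symmetric, as they are for one-dimensional sheaves, Proposition \ref{prop:window} gives subsheaves $\mathbb W_\delta\subset\DT$ whose stalks are the quasi-BPS categories of \cite{PT1} for the Ext quivers.

For one-dimensional sheaves of primitive class, remove the scalar automorphisms \cite{PY}. Crossing a wall between two generic stability conditions is then a flop, so the two moduli spaces have equivalent DT categories.

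The Ext quivers on the DT/PT wall \cite{PT2} satisfy (1)--(3), with PT on the negative side and $R'$ the additional framing arrows. So Theorem \ref{thm:wall} embeds the PT category in the DT category, for any presentation of that wall as in Assumption A.

\subsection{Earlier work and the method}
Toda \cite{To2} constructed DT categories of local surfaces by dimensional reduction, and proved cases of his conjecture for them. Semiorthogonal decompositions for quivers and for stacks attached to surfaces appear in \cite{PT1,PT2,BPT}. For Deligne--Mumford stacks, Hennion--Holstein--Robalo \cite{HHR1,HHR2} glue matrix factorizations up to isotopy of functors. From them we take the idea of dividing the space of all Darboux charts by quadratic bundles. Obstructions in degrees $2$ and $3$ also occur in their work.

We replace Darboux charts by flat families of formal Darboux coordinates, in the style of Fedosov \cite{Fe} and Dolgushev \cite{Do}. Such a family involves polyvector fields of all degrees, on a graded manifold whose odd directions account for the stabilizers. Kontsevich's formality morphism \cite{Ko} turns it into a curved $A_\infty$-algebra. Teleman \cite{Te} used formality in a related way for Morse--Bott functions. Two features of the resulting categories drive the proofs. Kontsevich's formula is strictly compatible with Kn\"orrer periodicity, and all the gluing functors respect the weights of stabilizers. The second lets us globalize the windows of \cite{HL,BFK,SVdB,HLS}.

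\subsection{What is not proved}
We work in the analytic topology, and we do not compare different presentations in Assumption A. We do not show that the class in Theorem \ref{thm:glue}(d) vanishes for Calabi--Yau threefolds. We do not glue the Hall product of \cite{Pa}, and so we do not identify $\mathcal C$ with a sum of Hall products.

\subsection{Outline of the paper}
Section \ref{s:back} contains background. In Section \ref{s:charts} we define charts and their categories. In Section \ref{s:space} we determine the homotopy type of the space of charts. Theorem \ref{thm:glue} is proved in Section \ref{s:glue}, and Theorem \ref{thm:wall} in Section \ref{s:wall}.

\subsection{Notations and conventions}
We work over $\mathbb C$. Sheaves of categories take values in the $\infty$-category of idempotent complete $\Z/2$-graded dg categories, and $A_\infty$-categories are regarded as objects of it. Since $X$ is finite dimensional, equivalences of sheaves are detected on stalks. Sections, maps and connections are $G$-invariant unless we say otherwise. A factorization of $f$ has a differential $\alpha$ with $\alpha^2+f=0$. Koszul signs are suppressed.

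\section{Background material}\label{s:back}

\subsection{Darboux charts}
For $W\to X$ \'etale and affine, write the base change of $\X$ as $\X_W=[\Spec A_W/G]$, with $A_W$ an equivariant cdga. Closed forms on $[\Spec A/G]$ are computed by the Cartan complex $(\mathrm{DR}(A)\otimes\Sym\g^\vee)^G$ \cite{Ye}.

A \emph{Darboux chart} is a smooth affine $G$-variety $U$, with an invariant function $f$ vanishing at its critical points, and a symplectic equivalence over $BG$ between some $\X_W$ and
\[\mathrm{Crit}(f)=\big[\Spec\Sym_{\OO(U)}(T_U[1]\oplus\g[2])\big/G\big].\]
The differential is given by $df$ and by the action of $\g$.

By Park \cite[Theorem B]{Pk}, $\X$ is \'etale locally at $z$ the critical locus of a function on a smooth quotient stack $[U_0/H]$. By the equivariant Morse lemma and Luna's fundamental lemma \cite{AHR}, we may assume that this chart is pulled back from an \'etale neighbourhood of $x$, that $U_0\to T_x$ is strongly \'etale, and that the function $f_0$ vanishes to third order at the fixed point $z$. After shrinking, the $G$-torsor on $\mathrm{Crit}(f_0)$ is induced from $H\subset G$. So $G\times_HU_0$ is a Darboux chart, which we call \emph{minimal}. For an orthogonal representation $(Q,q)$ of $H$, we also have the chart $G\times_H(U_0\times Q)$ with function $f_0+q$.

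\subsection{Sheaves of matrix factorizations}\label{ss:mf}
For $V\subset W$ open, let $\widehat U_V$ be the formal completion of $U^{\mathrm{an}}$ along $Z_V=\pi^{-1}(V)$. Let $\sMF(U,f)$ be the sheafification of the category of equivariant factorizations of $f$ on $\widehat U_V$ with terms $\OO\otimes N$, where $N$ is a representation of $G$. Factorizations by equivariant projective modules are summands of these. For a semianalytic Stein compact $K\subset U\dq G$, the ring $\OO(K)$ is noetherian \cite{Fr}. A subscript $K$ denotes base change to it.

\begin{lemma}\label{lem:orlov}
The stalk of $\sMF(U,f)$ at $x$ is the idempotent completion of $\varinjlim_K\MF([U/G]_K,f)$, where $K$ runs over neighbourhoods of $x$.
\end{lemma}

\begin{proof}
We follow Orlov \cite{Or}. Holomorphic covariants are obtained from algebraic ones by base change \cite{Ne2}. Let $I$ be the ideal of $Z$ in $U$. For each $N$, the module $\bigoplus_k(I^k\otimes N)^G$ is finite over the finitely generated algebra $\bigoplus_k(I^k)^G$. So on covariants, completion along $Z$ is the flat base change to the $I^G$-adic completion of $\OO(K)$.

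Morphism spaces between factorizations are finite modules killed by a power of $I^G$, so this base change is fully faithful. A factorization over the completion is a summand of its product with the Koszul complex on generators of a high power of $I^G$. That product is an iterated extension of coherent factorizations killed by a power of $I^G$, and these are defined before completion.
\end{proof}

\subsection{Equivariant forms and bundles}
From now on $I$ is the ideal of $Z$ in $M$. Let $V\subset X$ be a Stein open set and $\Sigma$ a product of simplices. Consider the forms on $M\times\Sigma$ which are holomorphic along $M$, smooth along $\Sigma$, and completed along $Z_V$. Let $\Omega=\Omega(V,\Sigma)$ be obtained by adjoining coordinates $u^a$ on $\g$, of degree $2$. It has the Cartan differential
\[d=d_M+d_\Sigma-u^a\iota_a,\qquad d^2=-u^aL_a,\]
where $L_a$ is the action of $\g$.

The space $Z_V$ is Stein, and we can average over a maximal compact subgroup. Hence invariant sections extend from closed invariant subspaces, and equivariant maps to smooth varieties extend to formal neighbourhoods.

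A \emph{bundle} is the image of an invariant idempotent on $\Omega^0\otimes N$, for $N$ a representation. It has connections, and $\nabla^2=F-u^aL_a$, where the equivariant curvature $F$ has degree $2$ and $\nabla F=0$. A \emph{germ} at $x$ is an object defined for some $V\ni x$, up to shrinking $V$.

\begin{lemma}\label{lem:germ}
A germ of a map of bundles is invertible if it is invertible along $z\times\Sigma$. Isomorphism classes of germs of bundles correspond to representations of $H$.
\end{lemma}

\begin{proof}
Extend the inverse from the closed orbit. The determinants of the two compositions are invariant functions which do not vanish along $x\times\Sigma$, hence are units for small $V$. A Luna slice gives an equivariant retraction onto $G/H$, so every representation of $H$ extends to a bundle. Finally, a smooth family of representations of $H$ over $\Sigma$ is trivial, and a trivialization extends.
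\end{proof}

\subsection{Formality}
Kontsevich \cite{Ko} constructed an $L_\infty$-morphism $(\mathcal U_n)$ from polyvector fields on a formal affine space to polydifferential operators. The same formula works on graded spaces \cite{CF}. We use the following properties.

(K1) The $k$-linear part of $\mathcal U_n$ is a sum over graphs with $n$ interior vertices, $k$ boundary vertices and $2n+k-2$ edges, without double edges. The weight of a graph is the integral of a product of angle forms, one for each edge, over a configuration space $C_{n,k}$ of dimension $2n+k-2$. The map $\mathcal U_1$ is the HKR map.

(K2) The $\mathcal U_n$ commute with linear changes of coordinates. Their values vanish when an argument is constant.

(K3) For $n\geq2$, the map $\mathcal U_n$ vanishes if one input is a linear vector field, or if all inputs are vector fields.

\subsection{Windows}\label{ss:hls}
For a cocharacter $\nu$ and a virtual representation $N$, let $|N|_\nu$ be the sum of the positive $\nu$-weights of $N$. Let $H$ be connected and $R$ self-dual, and set
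\[\mathbf P=\{\chi\mid \langle\nu,\chi\rangle\leq\tfrac12(|R|_\nu-|\h|_\nu)\text{ for all }\nu\}.\]
For a real character $\delta$, let $\mathbb M_\delta$ be the sum of the bundles $\OO\otimes N$, over the irreducible $N$ whose weights lie in $\delta+\mathbf P$.

Suppose that $\ell$ is generic for $R$, and that the boundary of $\delta+\mathbf P$ contains no lattice point. Then $\mathbb M_\delta$ generates $D^b([R^{\ell\text{-ss}}/H])$, by Halpern-Leistner--Sam \cite[Theorem 3.2]{HLS}. The boundary of $\mathbf P$ lies in finitely many rational affine hyperplanes, none of them parallel to a generic $\ell$ \cite[Section 2]{HLS}. So the condition on $\delta$ holds if $t$ is irrational and $\delta-t\ell$ is rational.

\section{Charts and their categories}\label{s:charts}

\subsection{Charts}
\begin{defn}
Let $\Gamma$ be a graded bundle in degrees $[-2,1]$. Let $\A$ be the completion of $\Sym_\Omega\Gamma$ at the ideal $\n$ generated by $I$, $\Omega^1_M$, $u$ and $\Gamma$. A \emph{formal family} is such an algebra with a continuous derivation $D$ of degree one which extends $d$, preserves $\n$, and satisfies $D^2=-u^aL_a$. Isomorphisms are $\Omega$-linear and preserve $\n$ and $D$.
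\end{defn}

We write $\partial$ for the de Rham differential of $\A$ relative to $\Omega$. The formal Poincar\'e lemma holds for $\partial$. In particular, the complex of closed relative $2$-forms in the derived sense is quasi-isomorphic to the complex of strictly $\partial$-closed ones. The fiber of $\Omega^1_{\A/\Omega}$ at a point of $Z_V\times\Sigma$ is a complex, the \emph{cotangent fiber}.

\begin{defn}
A \emph{chart} $P$ is a formal family with $\Gamma=C[2]\oplus E[1]\oplus E^\vee\oplus C^\vee[-1]$, for bundles $E$ and $C$, such that $D$ kills
\[\omega_P=\sum\partial y\,\partial\xi+\sum\partial c\,\partial b.\]
Here $b,\xi,y,c$ are the generators of degrees $-2,-1,0,1$. Isomorphisms of charts are those induced by isomorphisms of $E$ and $C$.
\end{defn}

Thus $\A$ is the algebra of polyvector fields in the variables $y,c$, with the Schouten bracket. Choose connections on $E$ and $C$, and regard their curvature $F$ as a linear vector field.

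\begin{lemma}
There is a unique $S\in\A$ of degree zero, with constant term in $I$, such that
\[D=\nabla+\{S,-\},\qquad \nabla S+\tfrac12\{S,S\}+F=0.\]
\end{lemma}

\begin{proof}
The derivation $D-\nabla$ preserves $\omega_P$, so it has a unique Hamiltonian $S$ without constant term. The element $\kappa=\nabla S+\frac12\{S,S\}+F$ is central, so it lies in $\Omega^1$, and it is closed by the Bianchi identity. It is the value at the origin of $\pm\sum\partial_yS\,\partial_\xi S$. As $D\xi\in\n$, we get $\kappa\in I\Omega^1$.

The completed holomorphic de Rham complex resolves the constant sheaf \cite[Theorem IV.1.1]{Ha}. So $\kappa$ has local primitives. They are locally constant on $Z\times\Sigma$, so exactly one of them lies in $I$. By uniqueness these primitives glue to an invariant function, which we subtract from $S$.
\end{proof}

\subsection{The category of a chart}
Let $B_P=\prod_{p\geq0}B^p$, where $B^p$ is the degree $p$ part of $\Omega\otimes\widehat\Sym E^\vee\otimes\Lambda C^\vee$. Regard $B_P$ as $\Z/2$-graded, and define operations
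\[m=\nabla+(\text{product})+\sum_{n\geq1}\frac1{n!}\,\mathcal U_n(S,\dots,S).\]
Each edge of a graph replaces $\xi$ by $\partial_y$, or $b$ by $\partial_c$, and so raises the degree by one. By (K1),
\begin{equation}\label{eq:deg}
\text{the $k$-linear part of }\mathcal U_n(S,\dots,S)\text{ raises the degree by }2n+k-2.
\end{equation}
Hence the sum converges. A change of connection changes $S$ by a linear vector field, so $m$ does not depend on the connection, by (K3). Also by (K3), the term $F$ contributes only $\mathcal U_1(F)=F$ to the $L_\infty$ relation. So $m$ satisfies the curved $A_\infty$ relations up to the operator $-u^aL_a$, which vanishes on invariants. It is strictly unital by (K2).

An object of $\MF(P)$ is a $\Z/2$-graded bundle $N$ with a connection and an odd element $\alpha\in\mathrm{End}(N)\otimes B_P$ such that
\[F_N+\sum_{k\geq0}m_k(\alpha,\dots,\alpha)=0.\]
Morphisms are the invariant elements of $\Hom(N,N')\otimes B_P$, with the operations twisted by the elements $\alpha$. This is an $A_\infty$-category without curvature. For arbitrary $\alpha$, the left side $\kappa$ of this equation satisfies the Bianchi identity $m_1^\alpha(\kappa)=0$.

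By \eqref{eq:deg}, modulo positive degrees $B_P$ is the commutative ring $B^0$, with curvature the function part $S_0$ of $S$. So an object has a \emph{reduction} $(N,\alpha_0)$, which is a factorization of $S_0$ over $B^0$.

\subsection{Homotopy invariance}
\begin{prop}\label{prop:hom}
Pullback along any smooth map $\Sigma'\to\Sigma$ induces a quasi-equivalence of the categories $\MF(P)$.
\end{prop}

\begin{proof}
First consider $\{0\}\times\Sigma\subset[0,1]\times\Sigma$, and let $\tau$ be the coordinate on $[0,1]$. By parallel transport we may assume that the bundles involved are constant in $\tau$, with connections trivial in that direction. Write
\[B_P=B'\oplus d\tau\,B',\qquad m=m'+d\tau(\partial_\tau+r).\]
By \eqref{eq:deg}, all terms of $r$ raise the degree, except for one vector field $h$ of degree zero. Since $D\n\subset\n$, the field $h$ preserves the $(I,y)$-adic filtration.

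Call an operator \emph{admissible} if it is the sum of $h$, of multiplications by matrices of degree zero, and of terms raising the degree. For $L$ admissible, the equation $\partial_\tau a+La=a'$ has a unique solution with given initial value. Indeed, degree by degree and modulo each power of $(I,y)$, it is a linear differential equation with holomorphic parameters.

A morphism complex is the fiber of a chain map $\partial_\tau+L$ with $L$ admissible. This map is surjective, and its kernel restricts isomorphically to $\tau=0$. So restriction is fully faithful.

Given an object at $\tau=0$, solve $\partial_\tau\alpha+\sum r_k(\alpha,\dots,\alpha)=0$ by induction on the degree. The curvature $\kappa$ of the solution has no $d\tau$ component. The Bianchi identity gives $\partial_\tau\kappa+L\kappa=0$ with $L$ admissible, and $\kappa(0)=0$. So $\kappa=0$, and restriction is surjective on objects.

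The same holds at $\tau=1$. It follows that every self-map of $\Sigma$, being homotopic to the identity, induces a quasi-equivalence. The general case follows by the two-out-of-six property.
\end{proof}

\subsection{Kn\"orrer periodicity}
Let $Q$ be an orthogonal bundle with a metric connection. Let $s_a$ be local orthonormal coordinates on it, $\zeta_a$ the dual variables, and $q=\frac12\sum s_a^2$. There is a unique bivector $\varpi\in\Omega^2\otimes\Lambda^2Q$ with $\{q,\varpi\}+F_Q=0$. It satisfies $\nabla\varpi=0$ and $\{\varpi,\varpi\}=0$. So $E\oplus Q$, $C$ and $S+q+\varpi$ define a chart $P\oplus Q$. Let $\star$ be the Moyal product of $\varpi$ on $\Omega\otimes\widehat\Sym Q^\vee$.

\begin{lemma}\label{lem:prod}
On $B_{P\oplus Q}=B_P\,\widehat\otimes\,\widehat\Sym Q^\vee$, the curvature is $m_0^P+q$, and for $k\geq1$
\[m_k(a_1w_1,\dots,a_kw_k)=m_k^P(a_1,\dots,a_k)\,w_1\star\dots\star w_k,\]
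except that $m_1$ also contains the connection of $Q$.
\end{lemma}

\begin{proof}
Consider a graph with $n$ vertices labelled $S$, $i$ labelled $\varpi$, and $j$ labelled $q$. If it contributes, the edges from $S$-vertices end at $S$-vertices or on the boundary. The edges from $\varpi$-vertices end at $q$-vertices or on the boundary. By (K1), the number of edges from $S$-vertices is $2n+k-2+2j$.

Suppose $n\geq1$. The angle forms of these edges are pulled back from $C_{n,k}$, so $j=0$ and their product has top degree there. We may then integrate over the $\varpi$-vertices first, with the other points fixed. A vertex joined to two boundary points gives the constant that occurs in the Moyal product, whatever the positions of the two points. Summing over such vertices gives $w_1\star\dots\star w_k$.

If $n=0$, then $k+2j=2$. The case $k=2$ gives the Moyal product. In the case $j=1$, there are no $\varpi$-vertices since double edges are excluded, and we get $q$.
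\end{proof}

A \emph{spin bundle} is such a $Q$, of rank divisible by $4$, with an equivariant spin structure whose graded spinor module $\mathbb S$ is a bundle. Let $e_a$ be the Clifford generators. Put $\alpha_Q=\lambda\sum s_ae_a$, with the constant $\lambda$ chosen so that $\alpha_Q^2+q=0$ for the commutative product.

We claim that $\kappa=F_{\mathbb S}+q+\nabla\alpha_Q+\alpha_Q\star\alpha_Q$ vanishes. We have $\nabla\alpha_Q=0$, so $\kappa$ is independent of $s$ and lies in $\Omega^2\otimes\mathfrak{spin}(Q)$. The part of the Bianchi identity linear in $s$ says that $\kappa$ commutes with all $e_a$. Hence $\kappa=0$.

By Lemma \ref{lem:prod} and strict unitality, we obtain a strict functor
\[\Phi_Q\colon\MF(P)\to\MF(P\oplus Q),\qquad(N,\alpha)\mapsto(N\otimes\mathbb S,\alpha+\alpha_Q).\]
We have $\Phi_{Q\oplus Q'}=\Phi_{Q'}\Phi_Q$ up to the associativity of the tensor product. Isomorphisms of spin bundles act by strict natural isomorphisms.

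\begin{prop}\label{prop:kn}
The functor $\Phi_Q$ is an equivalence on idempotent completions.
\end{prop}

\begin{proof}
Filter the morphism complexes by degree. On the graded pieces only the reductions appear, and $\mathrm{End}(\mathbb S)\otimes\widehat\Sym Q^\vee$ with differential $[\alpha_Q,-]$ is a Koszul resolution of the base ring. So $\Phi_Q$ is a quasi-isomorphism on graded pieces, and hence fully faithful.

Let $\mathcal E'$ be an object over $P\oplus Q$, with reduction $\mathcal E'_0$. We first apply Kn\"orrer's argument \cite{Kn} to $\mathcal E_0'$. Each $s_a$ acts on it null-homotopically. So it is a summand of its product with the Koszul complex of the $s_a$, and the splitting can be averaged to be invariant. That product is homotopy equivalent to $(\mathcal E'_0|_{s=0}\otimes\mathbb S^\vee)\otimes\mathbb S$, because both resolve $\mathcal E'_0/(s)$.

If an object is a summand of an object of a triangulated subcategory, its sum with its shift lies in that subcategory. So, after replacing $\mathcal E'$ by $\mathcal E'\oplus\mathcal E'[1]$, there is a homotopy equivalence $g_0\colon\mathcal E_0\otimes\mathbb S\to\mathcal E'_0$ for some factorization $\mathcal E_0$ of $S_0$.

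We lift $(\mathcal E_0,g_0)$ to an object $\mathcal E$ and a closed morphism $g\colon\Phi_Q\mathcal E\to\mathcal E'$, by induction on the degree. By the Bianchi identity, the error in degree $p$ is a cocycle in the cone of
\[\Hom(\mathcal E_0,\mathcal E_0)\otimes B^p_P\longrightarrow\Hom(\mathcal E_0\otimes\mathbb S,\mathcal E'_0)\otimes B^p_{P\oplus Q}.\]
Changing the terms of degree $p$ changes the error by an arbitrary coboundary. The cone is acyclic by the first paragraph, so the lift exists. The cone of $g$ has contractible reduction, so it is zero by the filtration argument.
\end{proof}

\subsection{Standard charts}\label{ss:std}
Call a model $A$ of $A_W$ \emph{smooth} if it is a symmetric algebra on equivariant vector bundles of degrees $-1,-2$ over a smooth affine $G$-variety $U$. Let $V\subset W$. Let $J(A)$ be the completion of $\Omega\otimes A\otimes\Lambda\g^\vee$ along the diagonal copy of $Z_V$ in $M\times U$. With $c$ the tautological element of $\g^\vee\otimes\g$, define
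\[Dc=-u-\tfrac12[c,c],\qquad Da=d_Aa+c^iL_ia\quad(a\in A).\]
Choose an extension $\rho$ of $Z_V\to U$ to the formal neighbourhood in $M$, and a formal exponential map of $U$ along $\rho$. These make $J(A)$ a formal family.

If $A$ is the algebra of a Darboux chart $(U,f)$, then $J(A)$ is a chart with $E=\rho^*T_U$ and $C=\g$. We call it \emph{standard}. Its Hamiltonian is $f$ plus a vector field. By (K1) and (K3), only $\mathcal U_1$ contributes. So $B_P$ is the completion of $\Omega\otimes\OO(U)\otimes\Lambda\g^\vee$, with its commutative product, differential $D$ and curvature $f$.

\begin{prop}\label{prop:std}
For a standard chart $P$, the functor
\[\MF([\widehat U_V/G],f)\to\MF(P),\qquad(\OO\otimes N,\alpha_0)\mapsto(N,\alpha_0+c^iL_i^N)\]
is an equivalence on idempotent completions.
\end{prop}

\begin{proof}
The image satisfies the required equation because $F_N=u^iL_i^N$ and $\alpha_0$ is invariant. Extend the identity of $Z_V$ to a map $\sigma\colon\widehat U_V\to M$. Killing positive degrees and restricting to the graph of $\sigma$ gives a map $B_P\to\OO(\widehat U_V)$, with kernel $\mathfrak k$. It induces a left inverse of our functor, so it suffices to show that this left inverse is fully faithful.

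The quotient $\mathfrak k/\mathfrak k^2$ is the complex
\[\sigma^*T^*_M\to\sigma^*T^*_M\oplus\g^\vee\to\g^\vee.\]
Its terms are the conormal bundle of the graph, the generators $\Omega^1_M$ and $c$, and the generators $u$. The first map is the identity onto the first summand, and the second is minus the identity on the second summand. So the complex is contractible. For $k\geq1$, the $k$-th graded piece of a morphism complex is a tensor product with $\Sym^k(\mathfrak k/\mathfrak k^2)$, hence is acyclic. The filtration is complete, and the claim follows.
\end{proof}

\section{The space of charts}\label{s:space}

\subsection{Markings}
Let $P$ be a chart over $(V,\Sigma)$. Choose an affine \'etale $W\to X$ with a section over $V$, and a cofibrant model $A$ of $A_W$. Consider the pairs $(\gamma,\iota)$ of the following kind. First, $\gamma\in\n\otimes\g$ has degree one and
\[D\gamma+\tfrac12[\gamma,\gamma]+u=0.\]
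Then $D-\gamma^iL_i$ has square zero. Second, $\iota\colon A\to(\A,D-\gamma^iL_i)$ is a map of cdgas which reduces modulo $\n$ to the tautological map $A\to\OO(Z_V)$.

Such a pair maps the Cartan complex to relative forms on $\A$, by $\iota$ on $\mathrm{DR}(A)$ and by $\partial\gamma$ on $\g^\vee$. We keep only those pairs for which, on all cotangent fibers, $\g^\vee\to C^\vee$ is an isomorphism and $\mathbb L_\X\to\Omega^1_{\A/\Omega}$ is a quasi-isomorphism.

The pairs over $\Sigma\times\Delta^m$ form a Kan complex. It is the limit of a tower indexed by the powers of $\n$, in whose layers $A$ enters only through its cotangent complex. So its homotopy type does not depend on $A$ or $W$, and a smooth model $A$ may be used as well. Pulling back $\omega$ gives a natural map from this Kan complex to the space of closed relative $2$-forms. A \emph{marking} of $P$ is a point of the homotopy fiber over $\omega_P$.

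For a smooth model $A$, a pair $(\gamma,\iota)$ is the same as a map of formal families $\phi\colon J(A)\to\A$. Let $\omega_0$ be a strictly closed representative of $\omega$ on $J(A)$. A marking is then a pair $(\phi,\eta)$, where $\eta$ is a closed $2$-form of degree $-2$ and
\[\omega_P=\phi(\omega_0)+D\eta.\]
Standard charts have tautological markings. On $P\oplus Q$, the form $\sum\partial s_a\,\partial\zeta_a$ is $D$ of $\eta_Q=\pm\frac12\sum(\partial\zeta_a)^2$. So adding $\eta_Q$ takes markings of $P$ to markings of $P\oplus Q$, additively in $Q$.

Let $\mathcal N(V)$ be the realization of the simplicial $\infty$-groupoid of marked charts over $(V,\Delta^\bullet)$. Define $\mathcal Q(V)$ and $\mathcal S(V)$ in the same way, from orthogonal bundles with connection and from spin bundles. They are monoids under direct sum, and they act on $\mathcal N(V)$.

\subsection{The local classification}
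\begin{thm}\label{thm:local}
Let $P_0$ be a standard chart of a minimal Darboux chart at $x$. Then $Q\mapsto P_0\oplus Q$ is a weak equivalence of stalks $\mathcal Q_x\to\mathcal N_x$. Both stalks are equivalent to the classifying space of the topological groupoid of orthogonal representations of $H$. A chart corresponds to the quotient of $E_z$ by the kernel of the Hessian of $S_0$.
\end{thm}

\begin{proof}
All objects below are germs at $x$, and we use Lemma \ref{lem:germ} without mention. We repeatedly use the following observation.

$(*)$ Consider a simplicial set whose $n$-simplices are those elements of a $C^\infty(\Delta^n)$-module for which certain coefficients at $z$ satisfy an open condition. Suppose these coefficients can be prescribed by a linear section. Then evaluating them is a homotopy equivalence onto the singular complex of the open set.

Indeed, an $n$-simplex of $\Delta^1$ is an affine function $\Delta^n\to[0,1]$, and linear interpolation with this parameter is a simplicial homotopy. Apply $(*)$ to quadratic forms, to automorphisms of bundles and to connections. This shows that $\mathcal Q_x$ has the stated homotopy type.

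Let $A$ be the smooth model induced from the algebra of $\mathrm{Crit}(f_0)$ along $H\subset G$, and put $J=J(A)$. The cotangent fiber of $J$ at $z$ is
\[\h\xrightarrow{\ 0\ }T_x\xrightarrow{\ 0\ }T^*_z(G\times_HU_0)\to\g^\vee.\]
Interpolation as above contracts $\Delta^m$ to a vertex in the definition of markings. So $\mathcal N_x$ is the realization of the simplicial groupoid of triples $(P,\phi,\eta)$ over $\Delta^\bullet$.

\emph{Step 1: forgetting the coordinates.} Let $\mathcal Y$ be the simplicial groupoid of triples $(\A,\phi,\eta)$. Here $\A$ is a formal family, $\phi\colon J\to\A$ satisfies the two conditions on cotangent fibers, and $\omega'=\phi(\omega_0)+D\eta$ is nondegenerate. We claim that $\mathcal N_x\to\mathcal Y$ is a weak equivalence.

Every nondegenerate closed form $\omega'$ of degree $-1$ can be brought to the form $\omega_P$. Its part with coefficients in $\Omega^0$ identifies $\Gamma^{-1}$ and $\Gamma^{-2}$ with the duals of $\Gamma^0$ and $\Gamma^1$, and is then $\omega_P$. Suppose that $\omega'-\omega_P$ vanishes to order $j\geq1$ for the ideal generated by $\Gamma$ and $\Omega^{>0}$. Contraction with the Euler field gives it a primitive. The vector field dual to this primitive gives a change of coordinates which raises $j$. The composition of these changes converges.

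Fix $E$ and $C$. Let $\mathbf G$ be the simplicial group of automorphisms of the graded algebra $\A$ preserving $\n$, and $\mathbf G_\omega$ the stabilizer of $\omega_P$. The orbit map from $\mathbf G$ to nondegenerate closed forms is surjective, hence a Kan fibration. By $(*)$, it is equivalent to the orbit map from $\prod_i\Aut_H(\Gamma^i_z)$ to pairs of perfect pairings. Therefore the inclusion $\Aut(E)\times\Aut(C)\subset\mathbf G_\omega$ is a weak equivalence. The corresponding parts of $\mathcal N_x$ and $\mathcal Y$ are the quotients of one simplicial set by these two groups. This proves the claim.

\emph{Step 2: the normal form of $(\A,\phi)$.} On cotangent fibers at $z$, the map $\phi$ is a quasi-isomorphism which is bijective in degree $1$. By the shape of the fiber of $J$, it is injective. Its cokernel is an acyclic complex in degrees $[-2,0]$. So there are representations $\Gamma_1,\Gamma_2$ of $H$, in degrees $-1,-2$, whose elements $w$ and $Dw$ complete the coordinates of $J$ to coordinates of $\A$. Thus
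\[\A\cong J[[w,Dw]].\]
An endomorphism of this family over $J$ is given by arbitrary images of the $w$. It is invertible exactly when the diagonal blocks at $z$ on $\Gamma_1$ and $\Gamma_2$ are invertible. By $(*)$, the automorphism group is equivalent to $\Aut_H(\Gamma_1)\times\Aut_H(\Gamma_2)$.

\emph{Step 3: the form $\eta$.} Let $(\mathbb T,d)$ be the tangent fiber of $\A$ at $z$. The quotient $\mathbb T/\ker d$ is $\g/\h$, $\Gamma_1^\vee$, $\Gamma_2^\vee$ in degrees $-1,0,1$. It carries the pairing $\beta(k,k')=\omega'(k,dk')$.

The form $\omega'$ is nondegenerate on cohomology, and it pairs cycles with boundaries to zero. So it is nondegenerate if and only if $\beta$ is. The term $\phi(\omega_0)$ does not contribute to $\beta$, because the tangent fiber of $J$ has no boundaries in degrees $1$ and $2$. Hence $\beta(k,k')=\pm\eta(dk,dk')$, and $\beta$ can be prescribed linearly by choosing $\eta$.

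By $(*)$ and Step 2, $\mathcal Y$ is equivalent to the groupoid of triples $(\Gamma_1,\Gamma_2,\beta)$ with $\beta$ nondegenerate. The pairing $\beta$ identifies $\Gamma_2$ with $\g/\h$. What remains is the orthogonal representation $\Gamma_1^\vee$. For a chart this is $E_z$ modulo the kernel of the Hessian, and for $P_0\oplus Q$ it is $Q_z$.
\end{proof}

\section{Gluing}\label{s:glue}

\subsection{The construction}
Define $\Or$ as the sheafification of the homotopy quotient $V\mapsto\mathcal N(V)/\mathcal S(V)$.

\begin{proof}[Proof of Theorem \ref{thm:glue}(a)--(c)]
Fix $V$ and $n$. Marked charts over $(V,\Delta^n)$ form an $\infty$-category, in which a morphism $P\to P'$ is a spin bundle $Q$ with an isomorphism of marked charts $P\oplus Q\cong P'$. Let $\mathcal J(V)$ be the Grothendieck construction of these categories over $n$. Its classifying space is $\mathcal N(V)/\mathcal S(V)$.

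Send $P$ to the sheafification of $V'\mapsto\MF(P|_{V'})$. Pullback along maps of simplices and the functors $\Phi_Q$ make this a functor from $\mathcal J(V)$ to sheaves of categories on $V$, natural in $V$. By Propositions \ref{prop:hom} and \ref{prop:kn}, it sends every morphism to an equivalence. So it induces a map from $\mathcal N(V)/\mathcal S(V)$ to the space of sheaves of categories on $V$. These spaces form a sheaf in $V$, so the map factors through $\Or$.A spin orientation therefore gives a sheaf $\DT$. Locally, the orientation is represented by a marked chart $P$, and $\DT$ is the sheafification of $\MF(P)$.

By Theorem \ref{thm:local}, near $x$ the chart $P$ lies in the same component as a standard chart of $G\times_H(U_0\times Q)$, for some $Q$. Proposition \ref{prop:std} now gives (a).

For (b), let the choices in Subsection \ref{ss:std} depend on $\Delta^\bullet$. They form a tower of affine spaces over $C^\infty(\Delta^\bullet)$, hence a contractible simplicial set. So they define a section of $\Or$. The functor of Proposition \ref{prop:std} is natural in these choices.

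For (c), charts, spin bundles and objects restrict from $Z_V$ to $Z'_{V'}$, whenever $V'\subset\theta^{-1}(V)$. Markings restrict because $Z'\to Z$ is \'etale. Standard charts restrict to standard charts, compatibly with Proposition \ref{prop:std}.
\end{proof}

\subsection{Orientations}\label{ss:or}
The sum of spin bundles is symmetric monoidal. Indeed, the Koszul swap of two spinor modules of rank four bundles is an involution. It is a scalar multiple of a spin lift of the permutation. That lift is a product of four anticommuting unit vectors, so it is also an involution, and the scalar is $\pm1$.

Let $\mathbf K$ be the quotient of $\coprod_kBO(k)$ by $\coprod_kB\mathrm{Spin}(4k)$. By group completion, it is an infinite loop space whose only nonzero homotopy groups are $\Z/4,\Z/2,\Z/2$, in degrees $0,1,2$.

\begin{proof}[Proof of Theorem \ref{thm:glue}(d)]
Let $\mathcal G$ be the sheaf $V\mapsto\mathrm{Map}([Z_V/G],\mathbf K)$. The space $Z_V$ retracts onto the Kempf--Ness set, which is proper over $V$ \cite{Ne1}. So $\mathcal G_x=\mathrm{Map}(BH,\mathbf K)$.

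The rank and the Stiefel--Whitney classes give a map $\mathcal Q_x\to\mathcal G_x$ with fiber $\mathcal S_x$. By Assumption B, we have $H^1(BH,\Z/2)=0$, and every class in $H^2(BH,\Z/2)$ is $c_1(\chi)$ for a character $\chi$. Hence every component of $\mathcal G_x$ contains a representation
\begin{equation}\label{eq:hyp}
\chi\oplus\chi^{-1}\oplus\mathbb C^j.
\end{equation}

Let $\mathcal Q_g$ be the fiber over $g\in\mathcal G_x$. Choose points $Q\in\mathcal Q_g$ and $Q'\in\mathcal Q_{-g}$. Adding $Q'$ and then $Q$ gives equivariant maps $\mathcal Q_g\to\mathcal S_x\to\mathcal Q_g$. Their composition adds a spin bundle, so it is homotopic to the identity on $\mathcal Q_g/\mathcal S_x$. This quotient is thus a retract of $\mathcal S_x/\mathcal S_x$, which is a point. We conclude that $\mathcal Q/\mathcal S\simeq\mathcal G$ after sheafification.

By Theorem \ref{thm:local}, $\Or$ is a torsor under $\mathcal G$. It has a section exactly when the induced $\mathbf K$-torsor on $[Z/G]$ has one. The rank of $E$ trivializes the $\Z/4$ layer of this torsor. A marked chart gives the square root $\det E^\vee\otimes\det C$ of $\det\mathbb L_\X$, and adding $Q$ multiplies it by $\det Q$. So the next layer is the gerbe of square roots. Over a chosen square root there remains a $K(\Z/2,2)$-torsor, which is classified by $H^3([Z/G],\Z/2)$.
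\end{proof}

\section{The wall-crossing theorem}\label{s:wall}

In this section we fix a spin orientation and make Assumption B.

\subsection{Weights}
Let $p\in Z_V$, and let $\nu$ be a cocharacter of its stabilizer. For an object $\mathcal E=(N,\alpha)$ of $\MF(P)$, evaluate $\alpha_0$ at $p$, at $y=0$, and at a point of $\Sigma$. This gives a $\Z/2$-graded complex $\mathcal E_p$ of representations of the stabilizer. Define
\[\mathrm{wt}(\mathcal E;p,\nu)=(\text{largest $\nu$-weight of }H^*(\mathcal E_p))-\tfrac12\big(|E^\vee_p|_\nu-|\g|_\nu\big).\]
It is $-\infty$ if $\mathcal E_p$ is acyclic. Evaluation is a functor, so the definition extends to summands.

\begin{lemma}
The number $\mathrm{wt}(\mathcal E;p,\nu)$ is well defined for local sections $\mathcal E$ of $\DT$.
\end{lemma}

\begin{proof}
We check that it is preserved by the functors used in the gluing. Along a path in $\Sigma$, the equation for $\alpha$ gives $\partial_\tau\alpha_0+h(\alpha_0)+[\epsilon,\alpha_0]=0$ for some $\epsilon$. The field $h$ vanishes at $(p,y=0)$. So the complexes $\mathcal E_p$ along the path are isomorphic. This also covers a summand $\mathcal E$, since $\mathcal E\oplus\mathcal E[1]$ is an object.

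Next, $(\Phi_Q\mathcal E)_p=\mathcal E_p\otimes\mathbb S_p$. The largest weight of $\mathbb S_p$ is $\frac12|Q_p|_\nu$, which cancels the change in $\frac12|E_p^\vee|_\nu$.
\end{proof}

For $\delta\in\mathrm{Pic}(\X)_{\mathbb R}$ and a perfect complex $\mathcal V$, let $\mathbb W_\delta\subset\DT$ be the full subsheaf defined by
\begin{equation}\label{eq:win}
\mathrm{wt}(\mathcal E;p,\nu)\leq\langle\nu,\delta_p\rangle-\tfrac12|\mathcal V_p^\vee|_\nu\quad\text{for all }(p,\nu).
\end{equation}

\begin{prop}\label{prop:window}
Suppose that $T_x=R\oplus R'$, with $R$ self-dual and $[R']=[\mathcal V_z]$ modulo trivial representations. Near $x$ there is an equivalence $\DT\simeq\sMF(U_1,f_1)$, where $U_1=U_0\times\mathbb A^j$ with the action of $H$, and $f_1$ is $f_0$ plus a sum of squares. It is compatible with restriction to open substacks.

For some character $\chi$ and $\delta'=\delta_z+\chi/2$, it identifies the stalk of $\mathbb W_\delta$ with the thick subcategory generated by the factorizations whose terms are sums of summands of $\mathbb M_{\delta'}$.
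\end{prop}

Here $\mathbb M_{\delta'}$ is formed from $R$ as in Subsection \ref{ss:hls}. For $\mathcal V=0$ and $R'=0$, this is the definition of a quasi-BPS category \cite{PT1}.

\begin{proof}
By Subsection \ref{ss:or}, near $x$ the orientation is that of the chart $U_0\times Q$, with $Q$ as in \eqref{eq:hyp}. Remove $\chi\oplus\chi^{-1}$ by Kn\"orrer periodicity, using the Koszul factorization. The proof of Proposition \ref{prop:kn} for reductions shows that this is an equivalence, also on open substacks. The Koszul factorization has weights $0$ and $\chi^{\pm1}$. So it changes $\mathrm{wt}$ by $\pm\frac12\langle\nu,\chi\rangle$, which is the stated change of $\delta$, up to inverting $\chi$.

The base ring at $x$ is local. So every factorization is the sum of a contractible one and of one whose differential vanishes at $z$. The latter has underlying bundle $\OO\otimes N$, where $N$ is the cohomology of its fiber at $z$. Since $|T_x^\vee|_\nu-|\mathcal V_z^\vee|_\nu=|R|_\nu$, condition \eqref{eq:win} at $z$ says exactly that the weights of $N$ lie in $\delta'+\mathbf P$.

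Conversely, assume this condition on $N$. Any pair $(p,\nu)$ over a small neighbourhood of $x$ is conjugate to one with $p$ in the slice and $\nu$ in $H$. The weights of $H^*(\mathcal E_p)$ are among those of $N$. The $\nu$-weights of the tangent space, of $\delta$, and of the class of $\mathcal V$ are the same at $p$ as at $z$. So \eqref{eq:win} holds at $(p,\nu)$.
\end{proof}

\subsection{The semistable loci}
Keep this notation, and let $\mathcal Y^\pm=[U_1^{\ell^\pm\text{-ss}}/H]$. Their good moduli spaces are projective over $U_1\dq H$. By Proposition \ref{prop:window}, near $(\theta^\pm)^{-1}(x)$ the sheaf $\DT^\pm$ is the sheaf $\sMF$ of $\mathcal Y^\pm$.

\begin{lemma}\label{lem:gaga}
The stalk of $\theta^\pm_*\DT^\pm$ at $x$ is the idempotent completion of $\varinjlim_K\MF(\mathcal Y^\pm_K,f_1)$.
\end{lemma}

\begin{proof}
Drop the sign. We use the description of $\sMF$ in Lemma \ref{lem:orlov}, which is linear over holomorphic functions. Call a section \emph{algebraic} if it comes from $\MF(\mathcal Y_K,f_1)$. The sheaves of morphisms have coherent cohomology on the good moduli space. So the comparison functor is fully faithful, by GAGA for projective morphisms.

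Algebraic objects generate every stalk. To see this, recall that a stalk is generated by stabilizations of coherent sheaves on the zero fiber of $f_1$. Stratify the zero fiber by smooth substacks. They remain regular after the analytic base change, so their derived categories are generated by the bundles $\OO\otimes N$. Noetherian induction gives the claim.

Let $\mathcal E$ be a section over the compact preimage of $K$. There are an algebraic object $\mathcal F$ and an integer $n$ such that $\mathcal E$ is locally a summand of an $n$-fold extension of sums of shifts of $\mathcal F$. Put $\mathcal E_0=\mathcal E$. By Serre's theorems, there is a map to $\mathcal E_i$ from a finite sum of shifts of twists $\mathcal F(-k)$ which is surjective on the cohomology sheaves of $\mathcal{H}om(\mathcal F,\mathcal E_i)$. Let $\mathcal E_{i+1}$ be its cone.

The maps $\mathcal E_i\to\mathcal E_{i+1}$ vanish on the cohomology sheaves of $\mathcal{H}om(\mathcal F,-)$. So any composition of $n$ of them vanishes on those of $\mathcal{H}om(\mathcal E,-)$. Hence $\varinjlim_i\mathcal{H}om(\mathcal E,\mathcal E_i)$ is acyclic. Cohomology of a compact space of finite dimension commutes with filtered colimits, so $\mathcal E\to\mathcal E_i$ is zero for some $i$. Then $\mathcal E$ is a summand of the fiber of this map, which is algebraic.
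\end{proof}

\subsection{Proof of Theorem \ref{thm:wall}}
Take $\delta=t\ell^-$ with $t$ irrational, and $\mathcal V$ as in the definition of a flip. Consider the restriction functors
\[\theta^-_*\DT^-\xleftarrow{\ \mathrm{res}^-\ }\mathbb W_\delta\xrightarrow{\ \mathrm{res}^+\ }\theta^+_*\DT^+.\]
We show that $\mathrm{res}^-$ is an equivalence, and that $\mathrm{res}^+$ is fully faithful with a right adjoint. For a flop, the argument for $\mathrm{res}^-$ applies to $\mathrm{res}^+$ too.

Fix $x$, put $\mathbb M=\mathbb M_{\delta'}$ and $T=T_x\oplus\mathbb C^j$, and absorb $\mathbb C^j$ into $R$. By Subsection \ref{ss:hls}, no weight of $\mathbb M$ lies on the boundary of $\delta'+\mathbf P$. So for each $\nu\neq0$, the $\nu$-weights of $\mathbb M$ lie in an open interval of length $|R|_\nu-|\h|_\nu$. This length is at most the width of the window of a Kempf--Ness stratum of $T$ with cocharacter $\pm\nu$. By \cite[Theorem 2.10]{HL},
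\[\mathrm{RHom}_{[T/H]}(\mathbb M,\mathbb M)\xrightarrow{\ \sim\ }\mathrm{RHom}_{[T^{\ell^\pm\text{-ss}}/H]}(\mathbb M,\mathbb M).\]
By condition (3), the stack $[T^{\ell^-\text{-ss}}/H]$ is a vector bundle over $[R^{\mathrm{ss}}/H]$. So $\mathbb M$ generates its derived category, by Subsection \ref{ss:hls}.

Both facts persist under the flat affine base change from $T\dq H$ to $\OO(K)$. Thus $\mathbb M$ has no higher self-extensions on $\mathcal Y_K^\pm$, and it is a tilting bundle on $\mathcal Y^-_K$. Its endomorphism algebra $\Lambda$ is finite over $\OO(K)$, and it has finite global dimension because $\mathcal Y^-_K$ is regular.

Morphisms between factorizations with terms in $\mathbb M$ are therefore computed by the same complexes before and after restriction. By Proposition \ref{prop:window} and Lemma \ref{lem:gaga}, both functors $\mathrm{res}^\pm$ are fully faithful.

We next argue as in Segal \cite{Se}. Let $\mathcal E$ be a coherent factorization on $\mathcal Y^\pm_K$. Then $\mathrm{RHom}(\mathbb M,\mathcal E)$ is an iterated extension of factorizations of finite $\Lambda$-modules. These have finite resolutions by factorizations of projective modules. So we obtain a triangle
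\[\mathcal E'=\mathbb M\otimes_\Lambda^{\mathbf L}\mathrm{RHom}(\mathbb M,\mathcal E)\to\mathcal E\to\mathcal E'',\]
in which $\mathcal E'$ has terms in $\mathbb M$, and $\mathcal E''$ is right orthogonal to all factorizations with terms in $\mathbb M$.

On $\mathcal Y^-_K$ we have $\mathcal E''=0$, since $\mathbb M$ is tilting. So $\mathrm{res}^-$ is an equivalence at $x$, and hence everywhere.

The triangle commutes with base change to the local ring of any point $x'$ near $x$. Factorizations with terms in $\mathbb M$ lie in the stalk of $\mathbb W_\delta$ at $x'$, by the proof of Proposition \ref{prop:window}. They generate this stalk, because they generate its image under $\mathrm{res}^-$. So on the positive side, $\mathcal E''$ is right orthogonal to $\mathbb W_\delta$ in a whole neighbourhood of $x$.

Triangles with this property are unique up to contractible choice, so they glue and define a right adjoint to $\mathrm{res}^+$. The required functor is $\mathrm{res}^+\circ(\mathrm{res}^-)^{-1}$. Taking global sections gives the semiorthogonal decomposition. \qed

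\end{document}
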